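# Hamilton decompositions of regular graphs of degree at least $n/3+O(1)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is an absolute constant $c$ such that the following hold for every $D$-regular graph $G$ on $n$ vertices with $D\ge n/3+c$. Here $\lambda$ denotes edge connectivity.

1. [*Hamilton decompositions*] $G$ has a decomposition into Hamilton cycles and at most one perfect matching if and only if $\lambda(G)\ge 2\lfloor D/2\rfloor$.
2. [*Optimal packings*] The maximum number of edge-disjoint Hamilton cycles in $G$ is $\min\{\lfloor\lambda(G)/2\rfloor,\ \min_v\lambda(G-v)\}$.
3. [*Cycles and matchings*] If $n$ is even and at least $D$ edges leave every set of odd size, then $G$ has a decomposition into $\lfloor\lambda(G)/2\rfloor$ Hamilton cycles and some perfect matchings.

The first statement extends a theorem of Csaba, Kühn, Lo, Osthus and Treglown, who treated $D\ge\lfloor n/2\rfloor$. The first two statements fail for $D=n/3-1$, so their degree bound is best possible up to the value of $c$.

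## 1. Introduction

### 1.1. Hamilton decompositions

Nash-Williams asked whether every $D$-regular graph on $n$ vertices with $D\ge\lfloor n/2\rfloor$ can be decomposed into Hamilton cycles and at most one perfect matching. For large $n$, Kühn and Osthus [10, 11] proved this when $D\ge(1/2+\varepsilon)n$, and Csaba, Kühn, Lo, Osthus and Treglown [4] proved it in full.

Below $n/2$ the graph may be disconnected, so a further hypothesis is needed. A Hamilton cycle has at least two edges in every cut, and so the graph must be $2\lfloor D/2\rfloor$-edge-connected. This holds automatically if $D\ge\lfloor n/2\rfloor$. Choi, Kang and Kim [3, Lemma 6.1] recently showed that it is sufficient when $D>(1/2-\eta)n$ for a small constant $\eta>0$. We determine, up to an additive constant, how far it remains sufficient.

**Theorem 1.1.** *There is a constant $c$ such that the following holds. Let $G$ be a $D$-regular graph on $n$ vertices with $D\ge n/3+c$. Then $G$ has a decomposition into Hamilton cycles and at most one perfect matching if and only if $G$ is $2\lfloor D/2\rfloor$-edge-connected.*

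Proposition 3.1 gives a counterexample with $n=3D+3$ for every even $D\ge4$.

### 1.2. Packing Hamilton cycles in regular graphs

Jackson [8] proved that every $2$-connected $D$-regular graph with $D\ge n/3$ is Hamiltonian. For $D\ge n/3+c$, his theorem and Theorem 1.1 are the two extreme cases of one formula. Write $\operatorname{ham}(G)$ for the maximum number of edge-disjoint Hamilton cycles in $G$.

**Theorem 1.2.** *There is a constant $c$ such that every $D$-regular graph $G$ on $n$ vertices with $D\ge n/3+c$ satisfies*
$$\operatorname{ham}(G)=\min\Big\{\lfloor\lambda(G)/2\rfloor,\ \min_{v\in V(G)}\lambda(G-v)\Big\}.$$

For large graphs of minimum degree at least $n/2$, regular or not, $\operatorname{ham}(G)$ was determined in [3].

We do not obtain the exact threshold. Apart from making $n$ large, the constant $c$ serves only to exclude graphs whose frame (see Section 5) has three parts and $O(n)$ exceptional edges. We expect Proposition 3.1 to be extremal, that is, we conjecture that both theorems hold for large $n$ whenever $D\ge\lfloor n/3\rfloor$.

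### 1.3. Hamilton cycles and perfect matchings

The $1$-factorization conjecture was proved for large $n$ in [4]. Chen, Folz and Shan [2] have since shown that for large regular graphs with $D\ge2\lfloor n/10\rfloor$, small odd cuts are the only obstruction to a $1$-factorization. In our range one can also pair up as many of the matchings into Hamilton cycles as the cuts allow. For $D\ge n/2-1$ this was shown in [4].

**Theorem 1.3.** *There is a constant $c$ such that the following holds. Let $G$ be a $D$-regular graph on an even number $n$ of vertices with $D\ge n/3+c$. Suppose that at least $D$ edges leave every vertex set of odd size. Then $G$ has a decomposition into $\lfloor\lambda(G)/2\rfloor$ Hamilton cycles and $D-2\lfloor\lambda(G)/2\rfloor$ perfect matchings.*

### 1.4. Overall structure of the argument

In Section 5 we split $G$ into at most three expanding pieces, one of which may be bipartite. This is a special case of the robust component structure of Kühn, Lo, Osthus and Staden [9]. As in [4], we then distribute the remaining 'exceptional' edges among path systems (Section 7) and extend these to cycles (Section 6).

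For the extension we use the decomposition theorems of Kühn and Osthus [10] and of Granet [7] as black boxes. These theorems give no control over which edges share a cycle. We get around this by building, in advance, everything that a small family of cycles needs outside a fixed set $W$. All these cycles enter $W$ from one common vertex and leave it to another, so their missing portions are interchangeable. Three such sets $W$ suffice to absorb the leftover of an approximate decomposition.

## 2. Notation

We write $\partial(S)$ for the number of edges leaving $S$. In a graph or digraph, $e(P,Q)$ is the number of pairs $(x,y)\in P\times Q$ such that $xy$ is an edge. A *path system* is a union of vertex-disjoint nontrivial paths. The constants in a hierarchy $a\ll b\ll1$ are chosen from right to left, and we ignore rounding where it plays no role. Constants hidden in $O(\cdot)$ are absolute.

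## 3. Derivation of Theorems 1.1–1.3 from the main structural result

We begin with the extremal example. It is a variant of the standard six-vertex example for the comb inequalities of the travelling salesman polytope. Replacing vertices by cliques to preserve non-decomposability is an idea used by Bryant and Dean [1].

**Proposition 3.1.** *For every even $D\ge4$ there is a $D$-edge-connected $D$-regular graph on $3D+3$ vertices with no Hamilton decomposition.*

**Proof.** Let $D=2k$. Form a $D$-regular multigraph from $k-1$ copies of the hexagon $auzvbw$, the $4$-cycle $auvb$ and two parallel edges $zw$. Every cut meets the hexagon at least twice. It also meets the six further edges at least twice, unless one side is $\{z,w\}$, in which case it meets the hexagon four times. So the multigraph is $D$-edge-connected.

Replace $a,b,z$ in turn by cliques $A,B,Z$ of order $D$, giving each clique vertex one of the old edges. The result is a simple $D$-regular graph. Each replacement preserves $D$-edge-connectivity. Indeed, if a cut splits the clique, then moving the smaller portion across does not enlarge the cut, and a set of $s\ge1$ clique vertices is left by $s(D-s+1)\ge D$ edges.

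Each of $A$, $A\cup\{u\}$, $B$, $B\cup\{v\}$ and $Z$ is left by exactly $D$ edges. So every cycle of a Hamilton decomposition would leave each of them exactly twice, and would therefore contain one edge from $u$ to $A$ and one from $v$ to $B$. The cycle through $uv$ then has no edge from $\{u,v\}$ to $Z$. Hence both its edges leaving $Z$ end at $w$, and it never leaves $Z\cup\{w\}$, a contradiction. ∎

The following result is proved in Section 7.

**Theorem 3.2.** *There is a constant $c$ such that the following holds. Let $G$ be $D$-regular on $n$ vertices with $D\ge n/3+c$, and let $k:=\lfloor D/2\rfloor$. Then $G$ has a decomposition into $k$ $2$-factors and at most one perfect matching which satisfies one of the following.*

*(i) All the $2$-factors are Hamilton cycles.*

*(ii) There is a set $C$ with $2\le|C|\le n-2$ whose cut has maximum degree $\Delta\le k$, such that at least $\min\{k,\lfloor\partial(C)/2\rfloor,\partial(C)-\Delta\}$ of the $2$-factors are Hamilton cycles. Moreover, each $2$-factor with no edge leaving $C$ consists of exactly two cycles.*

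**Proof of Theorem 1.2.** A Hamilton cycle meets every cut of $G$ twice and every cut of $G-v$ at least once. This gives the upper bound. The lower bound follows from Theorem 3.2, because $k\ge\lfloor\lambda(G)/2\rfloor$, $\partial(C)\ge\lambda(G)$ and $\partial(C)-\Delta\ge\lambda(G-v)$ for a vertex $v$ of maximum degree in the cut. ∎

**Proof of Theorem 1.1.** Necessity is clear. Suppose that $\lambda(G)\ge2k$. Every partition $S,S'$ of $V(G-v)$ satisfies $2e(S,S')=\partial(S)+\partial(S')-D\ge2k-1$. Thus $\lambda(G-v)\ge k$, and Theorem 1.2 gives $k$ edge-disjoint Hamilton cycles. ∎

**Proof of Theorem 1.3.** Apply Theorem 3.2. We are done if all the $2$-factors are Hamilton cycles, so assume that (ii) holds with $\partial(C)<2k$. Then $|C|$ is even, and hence so is $\partial(C)$. Moving a vertex across the cut produces an odd set, so $\partial(C)+D-2\Delta\ge D$. Thus we have $\partial(C)/2$ Hamilton cycles, and these use up the cut. In particular $\partial(C)=\lambda(G)$. Each other $2$-factor consists of even cycles on $C$ and on its complement, and so splits into two perfect matchings. ∎

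## 4. Tools

We use the inequalities of Chernoff, Chebyshev and Azuma, the last for both independent trials and random permutations. We also use two standard consequences of the theorems of Vizing and König.

- A graph of maximum degree at most $k$ splits into $k+1$ matchings whose sizes differ by at most one.
- For every $r$, a bipartite graph has an *equitable* $r$-edge-colouring. This means that the sizes of the colour classes differ by at most one, and so do their degrees at each vertex.

### 4.1. Expanding pairs

Let $\Gamma$ be a graph or digraph on at most $n$ vertices. A pair $(P,Q)$ of nonempty vertex sets is *$\nu$-expanding* if
$$e(P',Q')\ge\nu n\min\{|P'|,|Q'|\}\tag{4.1}$$
for all $P'\subseteq P$ and $Q'\subseteq Q$ with $|P'|+|Q'|\ge\min\{|P|,|Q|\}-\nu n$. In particular, all degrees in the pair are at least $\nu n$. We will use the following observation.

(∗) If $\big||P|-|Q|\big|\le\nu n$ and all degrees in the pair are at least $4\nu n$, then (4.1) only needs to be checked when $|P'|,|Q'|\ge\nu n$.

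Indeed, if $|P'|<\nu n$ then $Q'$ misses at most $3\nu n$ vertices of $Q$.

Inheritance results such as (iii) and (iv) below are well known for robust expanders (see [5]).

**Lemma 4.1.** *Let $(P,Q)$ be $\nu$-expanding in $\Gamma$.*

*(i) After deleting at most $\nu n/2$ vertices from each set and at most $\nu n/2$ edges at each vertex, the pair is $\nu/2$-expanding.*

*(ii) Every nonempty $S\subseteq P$ has at least $\min\{|Q|,|S|+\nu n\}$ outneighbours in $Q$.*

*Suppose also that $1/n\ll\xi\ll\nu'\ll\nu,p$ and $\big||P|-|Q|\big|\le\xi n$.*

*(iii) Keep each edge independently with probability at least $p$ or, if $\Gamma$ is undirected, orient each edge at random. With high probability the pair is then $\nu'$-expanding.*

*(iv) Let $P_1\subseteq P$ and $Q_1\subseteq Q$ be random sets which contain each vertex with probability $p$. Suppose that each is determined by at most $n$ independent trials, and that each trial affects at most two of its vertices. With probability $1-o(1/n)$, any $P_2\subseteq P$ and $Q_2\subseteq Q$ which differ from $P_1$ and $Q_1$ in at most $\xi n$ vertices form a $\nu'$-expanding pair.*

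*(v) Let $\Gamma$ be directed and $\xi\ll\beta\le\nu/2$. Let $f^+$ on $P$ and $f^-$ on $Q$ be integer functions with equal sums and values $(\beta\pm\xi)n$. Then some set of edges from $P$ to $Q$ has outdegrees $f^+$ and indegrees $f^-$.*

**Proof.** Parts (i) and (ii) follow from the definition. Part (iii) follows from (∗), Chernoff's inequality and a union bound.

For (iv), the weak regularity lemma [6] gives partitions $\{P^a\}$ of $P$ and $\{Q^b\}$ of $Q$ into boundedly many sets, and numbers $d_{ab}\in[0,1]$, such that
$$e(P',Q')=\sum_{a,b}d_{ab}|P'\cap P^a||Q'\cap Q^b|\pm\xi n^2$$
for all $P',Q'$. With the stated probability, $P_1$ and $Q_1$ contain a $p$-fraction of each of these sets and of each neighbourhood, up to an error $o(n)$. By (∗) it suffices to consider $P'\subseteq P_2$ and $Q'\subseteq Q_2$ of size at least $\nu'n$ with $|P'|+|Q'|\ge\min\{|P_2|,|Q_2|\}-\nu'n$.

Choose $P''\subseteq P$ with $|P''\cap P^a|=|P'\cap P^a|/p$ for all $a$, up to a total error of $2\xi n/p$. Choose $Q''$ similarly. Then (4.1) applies to $P'',Q''$, and so
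$$e(P',Q')\ge p^2e(P'',Q'')-O(\xi n^2)\ge\nu'n\min\{|P'|,|Q'|\}.$$

For (v), by the max-flow min-cut theorem we need $e(P',Q')\ge f^+(P')+f^-(Q')-f^+(P)$ for all $P',Q'$. The right-hand side is negative unless (4.1) applies. It is always at most $\min\{f^+(P'),f^-(Q')\}\le2\beta n\min\{|P'|,|Q'|\}$. ∎

### 4.2. Hamilton cycles in robust outexpanders

A digraph on $m$ vertices is a *robust $(\nu,\tau)$-outexpander* if, for every set $S$ with $\tau m\le|S|\le(1-\tau)m$, at least $|S|+\nu m$ vertices have at least $\nu m$ inneighbours in $S$. A bipartite digraph with two classes of size $m$ is a *bipartite robust $(\nu,\tau)$-outexpander* if this holds for all such $S$ lying in one class.

**Theorem 4.2.** *Suppose that $1/m\ll\nu\le\tau\ll\alpha$, and that $\Gamma$ is a digraph with all in- and outdegrees at least $\alpha m$.*

*(i) [12] If $\Gamma$ is a robust $(\nu,\tau)$-outexpander on $m$ vertices, then it has a Hamilton cycle.*

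*(ii) [10] If in addition $\Gamma$ is regular, then it has a Hamilton decomposition.*

*(iii) [7, Theorem 1.6] If $\Gamma$ is a regular bipartite robust $(\nu,\tau)$-outexpander with classes of size $m$, then it has a Hamilton decomposition.*

Let $P$ and $P^*$ be equal or disjoint, and suppose that all edges of $\Gamma$ go from $P$ to $P^*$ or from $P^*$ to $P$. Call a set $S$ *$\nu$-expanding* if both $(S\cap P,S\cap P^*)$ and $(S\cap P^*,S\cap P)$ are. By Lemma 4.1(ii), any two vertices of such a set are joined by a path of length at most $1/\nu+2$ inside it.

**Corollary 4.3.** *Let $1/n\ll\nu$.*

*(i) Suppose that the final vertices and the initial vertices of some disjoint, possibly trivial, directed paths form a $\nu$-expanding pair in $\Gamma$. Then edges of $\Gamma$ can be added to join the paths into one cycle.*

*Suppose that $V(\Gamma)=P\cup P^*$ is $\nu$-expanding and $|P|=|P^*|$.*

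*(ii) For distinct $x\in P$ and $y\in P^*$ there is a Hamilton path from $y$ to $x$.*

*(iii) If $\Gamma$ is regular, then it has a Hamilton decomposition.*

**Proof.** Let $m:=|P|$, choose $\tau\ll\nu$ and put $\nu_0:=\nu\tau/4$. Given $S\subseteq P$ with $\tau m\le|S|\le(1-\tau)m$, let $Q'$ consist of those vertices of $P^*$ with fewer than $\nu_0m$ inneighbours in $S$. If $|Q'|>m-|S|-\nu_0m$, then (4.1) gives $e(S,Q')\ge\nu\tau m^2/2$, which is impossible. So $\nu$-expansion implies (bipartite) robust $(\nu_0,\tau)$-outexpansion, and (iii) follows from Theorem 4.2.

For (i), contract each path to a vertex, delete loops and apply Theorem 4.2(i). For (ii), apply (i) to an auxiliary edge $xy$ together with the other vertices if $P=P^*$. If $P\ne P^*$, replace the other vertices by a perfect matching from $P\setminus\{x\}$ to $P^*\setminus\{y\}$, which exists by Hall's theorem. ∎

## 5. Frames

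A *frame* of $G$ is a partition of $V(G)$ into *parts*, together with an involution $P\mapsto P^*$ on the parts. The sets $P\cup P^*$ are its *blocks*. A block is *ordinary* if $P=P^*$ and *bipartite* otherwise. An edge is *standard* if it joins some part $P$ to $P^*$, and *exceptional* otherwise. If $G$ is $D$-regular and has $h$ exceptional edges, then counting degrees gives
$$\big||P|-|P^*|\big|\le2h/D.\tag{5.1}$$

The refinement argument below follows [9]. The use of a minimum cut to obtain (F3) also appears in [3].

**Lemma 5.1.** *Suppose that $1/n\ll\rho_1\ll\nu_1\ll\rho_2\ll\nu_2\ll\rho_3\ll\nu_3\ll\rho_4\ll1$. Let $G$ be $D$-regular on $n$ vertices with $D\ge n/3$. Then for some $r\le3$ there is a frame with the following properties, where $\rho:=\rho_r$ and $\nu:=\nu_r$.*

*(F1) Each part has size at least $0.3n$, each pair $(P,P^*)$ is $\nu$-expanding, and there are at most $\rho n^2$ exceptional edges.*

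*(F2) Each vertex lies in at least $D/4$ standard edges, and in at least $D/2$ if there is only one block.*

*(F3) If there are several blocks, then some ordinary block $C$ with $\partial(C)$ minimal among the ordinary blocks has the following property. Every vertex has degree at most $D/2$ in the cut given by $C$, and no edge outside this cut joins two vertices of cut degree exactly $D/2$.*

**Proof.** Call a frame *$r$-good* if it has at least $r$ parts, all of size at least $0.31n$, and at most $\rho_r^3n^2$ exceptional edges. The trivial frame is $1$-good and no frame is $4$-good. Take an $r$-good frame with $r$ maximal.

We claim that $e(P',Q')\ge2\nu n^2$ whenever $P'\subseteq P$ and $Q'\subseteq P^*$ have size at least $n/100$ and $|P'|+|Q'|\ge|P|-2\nu n$. Suppose not, and put $R:=P^*\setminus Q'$. Then $|R|\le|P'|+3\nu n$ and $e(P',R)\ge D|P'|-3\nu n^2$, so $e(P\setminus P',R)\le6\nu n^2$.

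We refine the frame as follows.

- If $P\ne P^*$, replace the block by the pairs $P',R$ and $P\setminus P',Q'$.
- If $P=P^*$, replace it by the ordinary blocks $P'\cap R$ and $P\setminus(P'\cup R)$ and the pair $P'\setminus R$, $R\setminus P'$.

There are now at most $9\nu n^2$ exceptional edges. A part of size at least $2000\nu n$ contains a vertex with at most $n/100$ exceptional edges. Hence its partner has size at least $0.32n$, and by symmetry so does the part itself. Merge the other parts into large ones. Both $P'$ and $P\setminus P'$ contain a large part, the latter because it receives almost all edges at $Q'$. So the new frame is $(r+1)$-good, a contradiction.

Let $Z$ be the set of vertices in at least $\rho n$ exceptional edges, so $|Z|\le2\rho^2n$. Consider all ways of redistributing $Z$ among the parts and, if there are several blocks, of choosing an ordinary block $C$. Take one which minimizes $\partial(C)$ and, subject to this, the number of exceptional edges.

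Moving one vertex of $Z$, or two adjacent ones, across the cut proves (F3). If two parts lie outside $C$, then moving a vertex of $Z$ between them shows that at least half of its edges outside the cut are standard. This gives (F2).

Finally, (4.1) follows from the claim when $|P'|,|Q'|\ge n/90$. If $|P'|<n/90$, then $Q'$ misses at most $n/80$ vertices of $P^*$, and (4.1) follows from (F2). ∎

## 6. Extending path systems to 2-factors

### 6.1. Decomposing a single block

In the next lemma each index $i$ asks for a path with prescribed ends which covers a prescribed set. The important hypothesis is (c), which is analogous to the localization of exceptional systems in [4].

**Lemma 6.1.** *Suppose that $1/n\ll\eta\ll\gamma\ll\nu'\ll\sigma\ll\nu$. Let $G$ be a graph on $V=P\cup P^*$ with $|V|\le n$, where either $P=P^*$, or $G$ is bipartite with classes $P,P^*$ of equal size. Suppose that $V$ is $\nu$-expanding. Let $T_1,T_2,T_3$ be disjoint $\nu'$-expanding sets of size at most $2\sigma n$, with $|T_a\cap P|=|T_a\cap P^*|+1$ if $P\neq P^*$.*

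*For each $i\le k$, let $U_i\subseteq V$ satisfy $|U_i\cap P|=|U_i\cap P^*|$, and let $x_i\in U_i\cap P$ and $y_i\in U_i\cap P^*$ be distinct. Put $Y_i:=(V\setminus U_i)\cup\{x_i,y_i\}$. Suppose that*

*(a) $|Y_i|\le\eta n$ for all $i$, and each vertex lies in at most $\eta n$ of the $Y_i$;*

*(b) $d_G(v)=r^+(v)+r^-(v)$ for all $v$, where $r^+(v):=|\{i:v\in U_i\setminus\{x_i\}\}|$ and $r^-(v):=|\{i:v\in U_i\setminus\{y_i\}\}|$;*

*(c) there are disjoint sets $I_1,I_2,I_3$ of $2\gamma n$ indices with $Y_i\subseteq T_a$ for all $i\in I_a$.*

*Then $G$ has a decomposition into $k$ paths, the $i$th of which joins $y_i$ to $x_i$ and has vertex set $U_i$.*

**Proof.** Choose constants with $\eta\ll\beta\ll\xi\ll\mu'\ll\gamma'\ll\gamma\ll\mu\ll\nu'$. Put $g:=\gamma n$ and $W_a:=V\setminus T_a$. Every edge lies inside some $W_a$.

**Step 1: Orienting $G$.** Orient the edges at random. By Lemma 4.1(i),(iii) we may assume that $V$ and all sets $T_a$, $W_a$, $W_a\cap W_b$ are $4\mu$-expanding. We may also assume that $\phi(v):=d^+(v)-r^+(v)$ satisfies $|\phi(v)|\le3\eta n$. Note that $\sum_v\phi(v)=0$.

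Lemma 4.1(v) gives a subdigraph with $d^+-d^-=\phi$ and semidegrees at most $2\beta n$. Indeed, if $P=P^*$, prescribe outdegrees $\beta n+\phi$ and indegrees $\beta n$. Otherwise take edges from $P$ to $P^*$ with outdegrees $\beta n+\phi$ and indegrees $\beta n-\phi$, together with a $\beta n$-regular set of edges from $P^*$ to $P$. After reversing this subdigraph, $G$ has semidegrees $r^\pm$.

**Step 2: Preparing the interchangeable paths.** Fix distinct $s_a,s'_a\in T_a\cap P$. Shrink $I_a$ to $g$ indices $i$ with $s_a,s'_a\notin Y_i$. For each $i\in I_a$ in turn, choose a short path from $s'_a$ to $x_i$ in $(T_a\cap U_i)\setminus\{y_i,s_a\}$. Then use Corollary 4.3(ii) to cover the rest of $T_a\cap U_i$ by a path from $y_i$ to $s_a$. We can do this with previously unused edges, since $\gamma\ll\mu$.

Also set aside $g$ edges from $s_a$ to $W_a$ and $g$ edges from $W_a$ to $s'_a$. Regard these as the edges leaving and entering a new vertex $z_a$, which we count as a vertex of $P$. Every Hamilton cycle on $W_a\cup\{z_a\}$ then completes the path of *any* index in $I_a$.

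For $v\in W_a$, let $f_a^\pm(v)\in\{g-1,g\}$ be the semidegrees that $v$ needs inside $W_a$ for a $g$-regular digraph on $W_a\cup\{z_a\}$. Put $f_a^\pm:=0$ on $T_a$.

**Step 3: Reserving three expanders.** Assign each unused edge to at most one of $\Gamma_1,\Gamma_2,\Gamma_3$ at random, to $\Gamma_a$ with probability $\gamma'$ if it lies inside $W_a$. By Lemma 4.1(iii) we may assume that $W_a$ and each $W_a\cap W_b$ are $\mu'$-expanding in $\Gamma_a$, and that $V$ is $\mu'$-expanding in $\Gamma:=\Gamma_1\cup\Gamma_2\cup\Gamma_3$. Use Lemma 4.1(v) to enlarge each $\Gamma_a$ with unused edges until it has semidegrees $f_a^\pm$.

Let $G'$ consist of the edges which are still unused. Its semidegrees lie between $k'-\eta n$ and $k'$, where $k':=k-3g$ is the number of remaining indices. Moreover, $V$ is $\mu$-expanding in $G'$.

**Step 4: Finding the other paths.** By Lemma 4.1(v) we can remove a sparse subdigraph from $G'$ to make it $(k'-\beta n)$-regular. Decompose the result into Hamilton cycles by Corollary 4.3(iii). Assign these cycles $C_i$ to $k'-\beta n$ of the remaining indices by a random bijection.

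By (a), for each vertex $v$ the expected number of $i$ such that $v$ is within distance three of $Y_i$ on $C_i$ is at most $7\eta n$. So we may assume that this number is at most $8\eta n$ for all $v$.

We now treat these indices in turn. The *cells* of $C_i$ are its vertices if $P=P^*$, and its edges from $P$ to $P^*$ otherwise. Mark each cell independently with probability $\beta$, and also mark all cells meeting $Y_i$. The unmarked cells form subpaths of $C_i$ leading from $P$ to $P^*$.

Let $S$ be the set of vertices outside $Y_i$ which lie in marked cells. If $P=P^*$, regard these as trivial paths. Otherwise $|S\cap P|=|S\cap P^*|$, and by Lemma 4.1(ii),(iv) we can cover $S$ by a matching from $P$ to $P^*$ in $\Gamma$. Add the auxiliary edge $x_iy_i$ as a further path.

Up to $O(\eta n)$ exceptions, the final vertices of all these paths are those vertices of $P^*$ whose own or following cell was marked at random. The analogue holds for the initial vertices. So by Lemma 4.1(iv) and Corollary 4.3(i) we can join the paths into one cycle with edges of $\Gamma$. Deleting $x_iy_i$ leaves the path required for $i$. We remove the edges it uses from $\Gamma$.

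A vertex loses edges of $\Gamma$, or keeps unused edges of $C_i$, only if its own cell or an adjacent one is marked. With high probability this happens at most $4\beta n$ times for each vertex. As long as this bound holds, $V$ stays $\mu'/2$-expanding in $\Gamma$, and each application of Lemma 4.1(iv) fails with probability $o(1/n)$. So the procedure succeeds with positive probability.

Find the paths for the last $\beta n$ indices entirely in $\Gamma$, using Corollary 4.3(ii).

**Step 5: Decomposing the leftover.** Add each unused edge of $G'$ to some $\Gamma_a$ for which $W_a$ contains both its ends. The semidegrees of $\Gamma_a$ now differ from $f_a^\pm$ by $O(\beta n)$. At each vertex the three errors sum to zero, because only the indices in $I_1\cup I_2\cup I_3$ remain.

We correct the errors by exchanges. Let $\psi^\pm$ be integer functions on $W_a\cap W_b$ with values $O(\beta n)$. Suppose that they are *consistent*, meaning that $\psi^+(P)=\psi^-(P^*)$ and $\psi^+(P^*)=\psi^-(P)$. Choose consistent functions $\chi^\pm$ with values $\xi n\pm1$. By Lemma 4.1(v), inside $W_a\cap W_b$ we can find a subdigraph of $\Gamma_a$ with semidegrees $\chi^\pm$ and one of $\Gamma_b$ with semidegrees $\chi^\pm+\psi^\pm$. Swapping them changes the semidegrees of $\Gamma_a$ by $\psi^\pm$. We do this three times.

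1. An exchange between $\Gamma_1$ and $\Gamma_2$ corrects $\Gamma_1$ on $T_3$. To achieve consistency, spread a compensating change evenly over $W_1\cap W_2\cap W_3$.
2. The errors of $\Gamma_1$ are consistent and now vanish outside $W_1\cap W_3$. An exchange with $\Gamma_3$ removes them.
3. The errors of $\Gamma_2$ now vanish on $T_3$, as $\Gamma_3$ has no edges there. An exchange with $\Gamma_3$ removes them, and then $\Gamma_3$ is correct too.

Each vertex has lost only $O(\xi n)$ edges of each $\Gamma_a$. So by (∗), adding $z_a$ to $\Gamma_a$ gives a $g$-regular digraph whose vertex set is $\mu'/4$-expanding. By Corollary 4.3(iii) it splits into $g$ Hamilton cycles, which complete the paths for $I_a$. ∎

### 6.2. Combining the blocks

Given a frame, call a subgraph $F$ *balanced* if $\sum_{v\in P}d_F(v)$ is even for each ordinary block $P$, and
$$\sum_{v\in P}d_F(v)-\sum_{v\in P^*}d_F(v)=2(|P|-|P^*|)$$
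for each bipartite block. Adding standard edges does not affect this property.

The *link* of a path system $F$ is the multigraph on the set of blocks which has one edge for each path of $F$, joining the blocks containing its ends.

**Lemma 6.2.** *Suppose that $1/n\ll\eta\ll\gamma\ll\nu'\ll\sigma\ll\nu$. Let $G$ be a $2k$-regular graph on $n$ vertices with a frame in which all pairs $(P,P^*)$ are $\nu$-expanding. Let $X,T_1,T_2,T_3$ be disjoint sets with $|X|\le\eta n$ and $|T_a|\le2\sigma n$. Let $F_1,\dots,F_k$ be edge-disjoint balanced path systems. Suppose that the following hold.*

*(E1) All pairs $(T_a\cap P,T_a\cap P^*)$ are $\nu'$-expanding. The parts of each bipartite block can be labelled so that $|P\setminus X|=|P^*\setminus X|$ and $|T_a\cap P|=|T_a\cap P^*|+1$ for all $a$.*

*(E2) The $F_i$ cover all exceptional edges, and each vertex of $X$ has degree two in each $F_i$.*

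*(E3) Each $F_i$ has at most $\eta n$ vertices, and each vertex outside $X$ lies in at most $\eta n$ of the $F_i$.*

*(E4) There are disjoint sets $I_1,I_2,I_3$ of $2\gamma n$ indices with $V(F_i)\subseteq X\cup T_a$ for all $i\in I_a$.*

*Then $G$ has a decomposition into $2$-factors, the $i$th of which contains $F_i$ and has as many cycles as the link of $F_i$ has components.*

**Proof.** If a block contains no end of $F_i$, add to $F_i$ a standard edge in that block, disjoint from $F_i$. As $F_i$ is balanced, all degrees in its link are even. An Euler tour of each component of the link pairs up the ends within each block, in such a way that joining the two ends of every pair gives one cycle per component.

In each block, join all but one of these pairs by paths of at most $O(1/\nu')$ standard edges. In a bipartite block, extend one end of the last pair by an edge if necessary, so that the two ends lie in different parts.

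We make all these choices greedily. We use new edges and new vertices, stay inside $T_a$ if $i\in I_a$, and avoid vertices which have already been added $\sqrt\eta n$ times. There are $O(\sqrt\eta n/\nu')$ such vertices, so Lemma 4.1(i) shows that this is possible.

In each block, let $U_i$ be the set of vertices of degree less than two in the enlarged $F_i$, and let $x_i,y_i$ be the remaining ends. Balancedness gives $|U_i\cap P|=|U_i\cap P^*|$. Now apply Lemma 6.1 to the unused edges of each block minus $X$, with $\eta^{1/3}$, $\nu'/2$, $\nu/2$ in place of $\eta$, $\nu'$, $\nu$. ∎

## 7. Proof of Theorem 3.2

It remains to construct the path systems required by Lemma 6.2. We first place a bounded number of edges in each of them so as to control its link. Almost all other edges fall into large families of interchangeable edges. For these we decide how many each path system receives before deciding which ones.

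### 7.1. Decomposing a small cut

**Lemma 7.1.** *Suppose that $1/k\ll1/K\le1$. Let $J$ be a bipartite graph with $\Delta(J)\le k$ and an even number $e\le7Kk$ of edges. Let $R$ be a graph on the vertices of $J$-degree greater than $0.9k$, each edge of which lies inside a vertex class of $J$. If $e<2.5k$, suppose that no edge of $R$ joins two vertices of $J$-degree $k$.*

*Then $J\cup R$ has a decomposition into $k$ path systems, each with $O(K)$ edges and with an even number of edges of $J$. At least $\min\{k,e/2,e-\Delta(J)\}$ of them are* open*, that is, have a component whose ends lie in different classes.*

**Proof.** First we deal with $J$. If $e\le2k$, take an equitable colouring with $e/2$ colours and leave the other classes empty. Each nonempty class has two edges, and is open unless they meet. At most one vertex has degree greater than $e/2$, so at least $\min\{e/2,e-\Delta(J)\}$ classes are open.

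If $e>2k$, take an equitable colouring with $k$ colours. Its classes are matchings of size at least two. Pair up those of odd size, and in each pair move an arbitrary edge from one class, the *giver*, to the other. The receiver had at least three edges, so one of them is disjoint from the new edge. Thus all classes are open path systems of even size.

Now we add $R$. If $e<2.5k$, then $R$ has at most one edge $xy$, and $d_J(x)+d_J(y)\le2k-1$. So the degrees of $x$ and $y$ sum to at most one in some class. Add $xy$ to that class.

If $e\ge2.5k$, then at least $k/2$ of the original matchings have three or more edges, whereas $e(R)=O(K^2)$. If at least $e(R)$ of these have even size, add the edges of $R$ to distinct ones. Each of them keeps an isolated edge of $J$. Otherwise assign a separate giver to each edge $xy$ of $R$. Let it give away its edge at $x$ if it has one, and then add $xy$ to it. In all cases open classes stay open. ∎

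### 7.2. Constructing the path systems

**Step 1: Choosing the constants and a frame.** Fix absolute constants with $1/K'\ll\varepsilon\ll1/K\le10^{-6}$. We take $c\ge20K'$. Since $n\ge c$, we may also take $c$ large enough to obtain a frame from Lemma 5.1 with $1/n\ll\rho\ll\nu\ll1/K'$.

The frame has at most three parts, so it has one of the following forms:

- (a) one ordinary block;
- (b) one bipartite block $A\cup B$;
- (c) two ordinary blocks, one of which is $C$;
- (d) three ordinary blocks $A,B,C$;
- (e) a bipartite block $A\cup B$ and an ordinary block $C$.

Here $C$ is as in (F3). In (d) and (e) some part has size at most $n/3\le D-c$. Every vertex of its partner then lies in at least $c$ exceptional edges. So
$$\text{in cases (d) and (e) there are at least }3K'n\text{ exceptional edges.}\tag{7.1}$$

In (c)–(e) call the cut given by $C$ *small* if $\partial(C)\le Kn$, and *large* otherwise. The *type* of an exceptional edge is the pair of parts containing its ends. We choose *linking types* as follows.

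- In (c) and (e) with a large cut, take one type of cut edge with at least $Kn/2$ edges.
- In (d) with a large cut, take two types with at least $Kn/2$ edges each. They exist since $\partial(A),\partial(B)\ge\partial(C)$.
- In (d) with a small cut, take the type $AB$. It has at least $2K'n$ edges.

In (b) and (e) define the *weight* of an edge to be its number of ends in $A$ minus its number of ends in $B$. Standard edges have weight zero, exceptional edges have weight $\pm1$ or $\pm2$, and the total weight is $D(|A|-|B|)$.

**Step 2: Removing a perfect matching.** Suppose that $D$ is odd. We build a small matching $M$ such that the uncovered vertices have even number in each ordinary block and are evenly split in a bipartite block.

Suppose first that the cut is small. If $\partial(C)$ is odd, or equivalently $|C|$ is odd, put into $M$ a cut edge which meets all vertices of cut degree greater than $\partial(C)/2$. This is possible since there are at most two such vertices, and if there are two then a cut edge joins them. If fewer than $2.5k$ cut edges remain, then at most two vertices still have cut degree $k$. If there are two and an edge outside the cut joins them, add that edge to $M$.

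Whether the cut is small or large, now add at most one edge of each linking type to correct the parities of the ordinary blocks.

In (b) and (e), put $m:=|A|-|B|$ and $m':=|A\setminus V(M)|-|B\setminus V(M)|$. Then $m'$ is even, $|m-m'|\le3$, and by symmetry we may assume that $m'\ge0$. We must add a matching of weight $m'$.

In (b) we have $m'=m$ and $e(G[A])\ge Dm/2$, so Vizing's theorem and (F2) give a matching of size $m/2$ in $A$.

In (e) we use the edges inside $A$ and, if the cut is large, those between $A$ and $C$. By (7.1) their total weight is at least $\max\{Dm-Kn,\,K'n/2\}$. By (F2) their maximum degree is at most $3D/4$. So Vizing's theorem gives a matching of weight at least $m+20$ among them. Delete its edges meeting $V(M)$ and keep a submatching of weight exactly $m'$. As $m'$ is even, this has an even number of cut edges.

By (5.1) we have $|M|=O(\rho n)$. So Corollary 4.3(ii) extends $M$ to a perfect matching by standard edges. Remove this perfect matching.

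From now on $G$ is $2k$-regular, whatever the parity of $D$. Let $H$ be its graph of exceptional edges and put $h:=e(H)$. If the cut is small, let $J$ be its current graph. By (F3) and the choice of $M$, Lemma 7.1 applies to $J$, with $R$ consisting of all edges outside the cut between vertices of $J$-degree greater than $0.9k$. Moreover,
$$\min\{k,e(J)/2,e(J)-\Delta(J)\}\ge\min\{k,\lfloor\partial(C)/2\rfloor,\partial(C)-\Delta\},\tag{7.2}$$
where the right-hand side refers to the original graph. Indeed, a vertex on the removed cut edge lost one from its degree, and every other vertex has degree at most $e(J)/2$.

**Step 3: Choosing the exceptional set.** Choose constants with $\rho\ll\theta_0\ll\dots\ll\theta_L\ll\nu'\ll\sigma\ll\nu$, where $L:=\lceil2/\varepsilon\rceil$. For some $j$, the vertices whose $H$-degree lies in $(\theta_jn,\theta_{j+1}n]$ have total $H$-degree at most $\varepsilon h$. Put $\eta_0:=\theta_j$ and $\eta_2:=\theta_{j+1}$, and choose further constants with
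$$\eta_0\ll\gamma\ll\eta_1\ll\eta_2.$$

Let $X$ consist of all vertices of $H$-degree greater than $\eta_0n$. In (b) and (e), also add as few vertices of $H$-degree at most $20h/n$ as are needed to achieve $|A\setminus X|=|B\setminus X|$. By (5.1),
$$|X|\le5h/(\eta_0n)\le\sqrt\rho\,n.$$
Call the vertices outside $X$ *light*. We will decompose $H$, together with all edges meeting $X$, into path systems $F_1,\dots,F_k$. We call the indices *colours*. Each light vertex will lie in at most $2\eta_0n$ of the $F_i$.

**Step 4: The initial path systems.** If the cut is small, let the $F_i$ be the decomposition of $J\cup R$ given by Lemma 7.1.

In case (b) with $h<K'n$, which we call the *sparse case*, we place all edges of $H$ and of $G[X]$ at once. Split $G[A]$ into $k+1$ matchings of almost equal size $O(K')$. Distribute the edges of one matching among distinct other ones, keeping all sizes within one of each other. Do the same for $G[B]$. Since $e(G[A])-e(G[B])=k(|A|-|B|)$, pairing the classes in order of size gives balanced path systems $F_i$. All but $O(K')$ of them are matchings. Add the boundedly many standard edges inside $X$ to distinct matchings.

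In all other cases start with empty $F_i$.

For each linking type, choose $2k-1$ further edges of that type: an *anchor* for each colour $i$, and a *switch* for each $i<k$. The anchor is added to $F_i$. The switch will later be added to one of $F_i$ and $F_{i+1}$. The ends of an anchor are *protected* in its colour, and the ends of a switch are protected in both its colours.

We require that the anchors and switches belonging to a colour are disjoint from each other and from the rest of its path system. We also require that each vertex is protected in at most $k/1000$ colours. This can be achieved greedily by avoiding vertices which already lie in $k/10^4$ chosen edges. At each step at most $10^5$ vertices are excluded, and $O(K)$ more if the cut is small. So an edge of the required type is always available.

**Step 5: Bundles and special colours.** We group the edges not yet chosen into *bundles*.

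- For $u\in X$ and a part $P$, the edges from $u$ to $P\setminus X$ form a *star bundle* if there are at least $\eta_1n$ of them.
- The exceptional edges of a given type with two light ends form a *light bundle* if there are at least $\varepsilon h$ of them.

Light bundles occur only if $h\ge n$, since otherwise all of $H$ was placed in Step 4. By (F2), every $u\in X$ has a star bundle of at least $0.49k$ standard edges.

The other edges which we still have to place are *loose*. They have maximum degree at most $3\eta_1n$, and there are at most $8\varepsilon h$ of them. Indeed, at most $4\varepsilon h$ have two light ends, and at most $|X|^2\le\varepsilon h$ lie inside $X$. Among the rest, at most $2\varepsilon h$ meet a vertex of $X$ of $H$-degree at most $\eta_2n$, and at most $2\eta_1n\cdot2h/(\eta_2n)\le\varepsilon h$ meet another vertex of $X$.

Put each light vertex into at most one of $T_1,T_2,T_3$ at random, into each with probability $\sigma$. With positive probability the following hold for each $a$.

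- Each bundle $E$ has at least $\sigma^2|E|/2$ edges whose light ends lie in $T_a$.
- For at least $6\gamma n$ colours $i$, all light vertices which lie in $F_i$ or are protected in colour $i$ belong to $T_a$.
- After adding $o(n)$ vertices to the sets $T_a$, condition (E1) holds.

The first statement follows from Chernoff's inequality for star bundles and from Chebyshev's inequality for light bundles. The second follows from Chebyshev's inequality, since each colour involves $O(K')$ vertices and each light vertex is involved in at most $2\eta_0n$ colours. The third follows from Lemma 4.1(iv).

Choose disjoint sets $I_a$ of $2\gamma n$ colours as in the second statement, and call these colours *special*.

**Step 6: Placing the loose edges.** Add each loose edge $xy$ in turn to a non-special colour $i$ such that

- neither $x$ nor $y$ is protected in colour $i$;
- $d_{F_i}(x)+d_{F_i}(y)\le1$;
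- $F_i$ has so far received fewer than $10^4\varepsilon h/k$ loose edges.

The first and third conditions exclude at most $3k/1000$ colours. If the cut is small, then $xy\notin J\cup R$, so $d_J(x)+d_J(y)\le1.9k$. In the sparse case there are no loose edges. Hence the second condition excludes at most $0.96k$ further colours, and a suitable colour exists.

**Step 7: Deciding the numbers of bundle edges.** Represent each edge of each exceptional bundle by a *token*, which records only the bundle. Tokens belong to *holders*, and each holder has *slots* in each colour.

- Each $u\in X$ holds the tokens of its exceptional star bundles. It has $2-d_{F_i}(u)$ slots in colour $i$, or none if it is protected in that colour.
- The tokens of a light bundle $E$ are shared among $\lceil|E|/k\rceil$ holders with at most $k$ tokens each. These holders have two slots in each colour.

Place the tokens of each holder into distinct slots of that holder. At least $k/3$ slots of each holder stay empty. For $u\in X$ this holds because of its standard bundle. For the moment we count a token as an edge of its type in the colour of its slot.

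Now place the switches. For each linking type, consider an ordinary block which meets this type but no other linking type, taking $C$ in case (e). For $i=1,\dots,k-1$ in turn, place the $i$th switch so that an even number of edges of colour $i$ leave this block. Colour $k$ then has this property too, since all degrees of $G$ are even. Together with Lemma 7.1, this shows that in every colour an even number of edges leave each ordinary block. So the colours are balanced in (a), (c), (d) and the sparse case.

In the remaining cases we have a bipartite block and $h\ge K'n$. Let $w_i$ be the weight of colour $i$ minus $2(|A|-|B|)$. The $w_i$ are even and sum to zero. Among all placements of the tokens with all $w_i$ even, choose one minimizing $\sum_i|w_i|$.

**Claim.** *All $w_i$ are zero.*

Put $s:=h/k$, so $s\ge K'$. There are at least $h/2$ tokens. Each colour has $O(\varepsilon s)$ actual edges and protected vertices. Give empty slots weight zero, and note that the weights of two slots of one holder differ by at most two.

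Write $i\succ j$ if there are two holders at each of which some slot of colour $i$ is heavier than some slot of colour $j$. In this case, swapping the contents of one or both of these pairs of slots moves weight exactly two from $i$ to $j$.

Call a holder *level for $i,j$* if it has two slots in each of these colours and all four have the same weight. We observe:

(†) If $w_i>w_j$ and $i\not\succ j$, then all but $O(\varepsilon s)$ holders are level for $i,j$.

Indeed, only $O(\varepsilon s)$ holders lack a slot in one of the two colours. These holders and the actual edges contribute $O(\varepsilon s)$ to $w_i-w_j$. With at most one exception, every other holder which is not level contributes at most $-1$.

Suppose that $w_i>0>w_j$. Then $i\not\succ j$ by minimality. By (†), the holders which are level for $i,j$ hold at least $h/3$ tokens. Consider such a holder with $t$ tokens. At least $\min\{t,k/3\}\ge t/6$ of its slots have a weight different from the common weight in colours $i$ and $j$. By averaging, there is a colour $\ell$ such that at least $s/36$ holders are level neither for $i,\ell$ nor for $\ell,j$.

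If $w_\ell>0$, then (†) gives $\ell\succ j$. If $w_\ell<0$, then it gives $i\succ\ell$. If $w_\ell=0$, then $i\succ\ell$, and after moving weight two from $i$ to $\ell$, (†) gives $\ell\succ j$. In each case we can decrease $\sum_i|w_i|$. This contradiction proves the claim.

The weight of a colour has the same parity as its number of cut edges. So all colours are now balanced.

**Step 8: Distributing the bundle edges.** We treat the bundles one at a time, first the light ones and last the standard ones. For an exceptional bundle $E$, let $a_i$ be its number of tokens in colour $i$. For the standard bundle $E$ at $u$, let $a_i:=2-d_{F_i}(u)$ at the time it is treated. In both cases $\sum_ia_i=|E|$ and $a_i\le2|E|/(\eta_1n)$.

Say that colour $i$ *blocks* an edge if a light end of that edge already lies in $F_i$. We will give each colour $a_i$ edges of $E$, only ever adding unblocked edges.

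Each edge is blocked by at most $4\eta_0n$ colours. Each colour blocks at most $\gamma|E|$ edges of $E$. For star bundles this holds because $|V(F_i)|\le\eta_0n$ throughout. For light bundles it holds because $|V(F_i)|=O(Kh/n)$ at that stage, and light vertices have $H$-degree at most $\eta_0n$.

The special colours need at most $12\gamma|E|/\eta_1\le\sigma^2|E|/10$ edges in total. So we can greedily give the colours in $I_a$ edges whose light ends lie in $T_a$.

Suppose that some other colour $i$ still needs an edge but blocks all unassigned edges, and let $e$ be one of these. At least $|E|/2$ edges of $E$ are then assigned to non-special colours. At most $\gamma|E|$ of them are blocked by $i$, and at most $8\eta_0|E|/\eta_1$ lie in colours which block $e$. So some non-special colour $j$ which does not block $e$ has an edge $e'\in E$ which is not blocked by $i$. Move $e'$ to $F_i$ and add $e$ to $F_j$. Repeating this, we distribute all of $E$.

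**Step 9: Completing the decomposition.** Every edge added after Step 4 has one end which is new to its colour, and its other end had degree at most one in that colour. So the $F_i$ are path systems, and no two paths were ever joined together. They are balanced and satisfy (E1)–(E4) with $\eta:=2\eta_0$. Apply Lemma 6.2.

In (a) and (b) there is only one block, so all the $2$-factors are Hamilton cycles. In the other cases, an anchor is only ever extended by standard edges, so it gives an edge of the link between the blocks containing its ends. If the cut is large, the anchors make every link connected. In all these cases Theorem 3.2(i) holds.

Suppose finally that the cut is small. The blocks other than $C$ lie in one component of every link, by the anchors in case (d) and trivially otherwise. No cut edge was added after Lemma 7.1 was applied. So every open colour still has a path with exactly one end in $C$, and its $2$-factor is a Hamilton cycle. A colour without cut edges has a link with exactly two components. Together with (7.2), this gives Theorem 3.2(ii). ∎
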